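\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ma}{\mathbf{A}}
\newcommand{\mb}{\mathbf{B}}
\newcommand{\mc}{\mathbf{C}}
\newcommand{\mg}{\mathbf{G}}
\newcommand{\mpp}{\mathbf{P}}
\newcommand{\mx}{\mathbf{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nnz}{\textup{nnz}}
\newcommand{\med}{\textup{med}}
\newcommand{\opt}{\textup{OPT}}
\newcommand{\prim}{\mathcal{P}}
\newcommand{\dual}{\mathcal{D}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}
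\newcommand{\bx}{\bar{x}}
\newcommand{\by}{\bar{y}}

\title{Asynchronous Area Convexity: Box-Simplex Games \\ without Logarithmic Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that solves box-simplex games to accuracy $\eps$ in time $O(\nnz(\ma)\cdot\eps^{-1})$, where $\ma\in\R^{n\times d}$ has columns of $\ell_1$ norm at most one. This removes the remaining $\log d$ factor from the runtime of Jambulapati and Tian \cite{JT23}. For columns of unequal norms, our runtime depends on their average norm instead of the largest. The algorithm runs each column on its own clock, and uses $O(\log d\cdot\eps^{-1})$ matrix-vector products, each restricted to a subset of the columns.

We also prove that every deterministic algorithm needs $\Omega(\log d\cdot\eps^{-1})$ matrix-vector products when $d\ge\eps^{-5}$, improving the $\widetilde\Omega(\eps^{-2/3})$ bound of Kornowski and Shamir \cite{KS24}. Our number of products is therefore optimal, and our runtime is out of reach for deterministic methods that only use full products. As an application, we solve $n\times n$ optimal transport in time $O(n^2\eps^{-1})$ using $O(\log n\cdot\eps^{-1})$ rounds.
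\end{abstract}

\section{Introduction}\label{sec:intro}

A box-simplex game, specified by $\ma\in\R^{n\times d}$, $b\in\R^d$ and $c\in\R^n$, is the problem
\begin{equation}\label{eq:game}
\min_{x\in[-1,1]^n}\max_{y\in\Delta^d} f(x,y),\quad\text{where } f(x,y):=x^\top\ma y-b^\top y+c^\top x .
\end{equation}
It contains box-constrained $\ell_\infty$ regression. Solvers for it underlie algorithms for maximum flow \cite{She17}, optimal transport \cite{JST19}, min-mean-cycle \cite{AP20}, and streaming and distributed graph problems \cite{AJJST22,GKZ25}.

Let $L:=\norm{\ma}_{1\to1}$ be the largest $\ell_1$ norm of a column, and let $\eps$ be the target duality gap. Sherman \cite{She17} introduced \emph{area convexity} to solve \eqref{eq:game} with $\widetilde O(L\eps^{-1})$ matrix-vector products. Jambulapati and Tian \cite{JT23} removed the logarithmic cost of his inner loop. Their algorithm makes $O(L\log d\cdot\eps^{-1})$ products with $\ma$, its entrywise absolute value $|\ma|$, and their transposes, and runs in time
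\begin{equation}\label{eq:old}
O\left(\nnz(\ma)\cdot\frac{L\log d}{\eps}\right).
\end{equation}
To our knowledge this is still the best bound in terms of these parameters. It leaves two questions.
\begin{enumerate}
\item\label{q:time} The factor $\log d$ is the range of entropy on the simplex. Must the runtime pay for it?
\item\label{q:query} How many products are necessary? Kornowski and Shamir \cite{KS24} proved that $\widetilde\Omega(\eps^{-2/3})$ are needed for $L=1$, and posed the gap to $\eps^{-1}$ as an open problem.
\end{enumerate}
We answer both for deterministic algorithms. The logarithm is unavoidable in the number of products, but it can be removed from the runtime.

\subsection{Our results}

\paragraph{Faster box-simplex games.} Our main result answers Question~\ref{q:time}.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that computes an $\eps$-approximate saddle point of \eqref{eq:game} in time
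\[
O\Big(n+d+\nnz(\ma)+\frac1\eps\sum_{j\in[d]}\nnz(\ma_{:j})\norm{\ma_{:j}}_1\Big).
\]
It uses $O((1+L\eps^{-1})\log(2d))$ products with column submatrices of $\ma$ and $|\ma|$ and their transposes. In particular, if $\eps\le L$ and $\ma$ has no zero rows or columns, the runtime is
\[
O\left(\nnz(\ma)\cdot\frac{L}{\eps}\right).
\]
\end{theorem}

There are no hidden logarithmic factors, and no assumptions on $b$, $c$ or the sparsity pattern. The first bound replaces $L$ by the average column norm, weighted by column sparsity. The gain over \eqref{eq:old} is thus a factor $\log d$ on every instance, and can be polynomial when few columns have large norm. The number of sequential rounds has the same bound as in \cite{JT23}: each round consists of $O(1)$ products and simple vector operations.

\paragraph{A matching lower bound on products.} Our second result answers Question~\ref{q:query}.

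\begin{theorem}\label{thm:lower}
Let $0<\eps\le\frac1{20}$ and $d\ge\eps^{-5}$. Consider a deterministic algorithm that accesses $\ma$ only through products of $\ma$, $\ma^\top$, $|\ma|$ or $|\ma|^\top$ with vectors of its choice. Suppose it returns an $\eps$-approximate saddle point of \eqref{eq:game} whenever $b$ and $c$ are zero, $\norm{\ma}_{1\to1}\le1$, and $\ma$ has at most $d$ rows and at most $d$ columns. Then on some such input it makes more than $\frac{\log d}{320\eps}$ products.
\end{theorem}

By scaling, the deterministic complexity in this model is $\Theta(L\log d\cdot\eps^{-1})$ whenever $L\eps^{-1}\ge20$ and $d\ge(L\eps^{-1})^5$. In particular, \eqref{eq:old} is the best possible for deterministic methods in this model that pay $\nnz(\ma)$ per product. Theorem~\ref{thm:main} is faster because a typical one of its products touches few columns. Table~\ref{tab:results} summarizes the comparison.

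\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\caption{\textbf{Deterministic bounds for box-simplex games}, for $L=1$. The last column is the runtime divided by $\nnz(\ma)$.}\label{tab:results}
\begin{tabular}{ccc}
\toprule
Reference & Products & Passes over the matrix\\
\midrule
\cite{She17} & $O(\log d\log(\eps^{-1})\cdot\eps^{-1})$ & $O(\log d\log(\eps^{-1})\cdot\eps^{-1})$\\
\cite{JT23} & $O(\log d\cdot\eps^{-1})$ & $O(\log d\cdot\eps^{-1})$\\
Theorem~\ref{thm:main} & $O(\log d\cdot\eps^{-1})$ & $O(\eps^{-1})$\\
\midrule
\cite{KS24} & $\widetilde\Omega(\eps^{-2/3})$ & \\
Theorem~\ref{thm:lower} & $\Omega(\log d\cdot\eps^{-1})$ & \\
\bottomrule
\end{tabular}
\end{table}

Theorem~\ref{thm:lower} does not cover randomized algorithms, and it is not a time lower bound for algorithms that read the entries of $\ma$. We also do not treat the box-spectraplex games of \cite{JT23}.

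\subsection{Our approach}

\paragraph{Charging work to dual mass.} View each column as a constraint, and let $s_j$ be its violation accumulated over time, in suitable units. Entropic methods give it a multiplier proportional to $e^{s_j}$. Since the multipliers have bounded total, $s_j=O(\log d)$, which is the logarithm in \eqref{eq:old}. A barrier $\psi(s)=\frac1{1-s}$ would keep $s_j$ below $1$ instead. The price is that a constraint near the barrier has to be updated often, at a rate of about $\psi'(s_j)/\psi(s_j)$.

Our main observation is that this rate is at most $1+\psi'(s_j)$, and that $\psi'(s_j)$ is essentially the multiplier of the constraint. If only the constraints near the barrier are updated often, the total work is bounded by the total dual mass, and in a game that mass is constant. We replace the barrier by an exponential of rate about $\log d$ once $1-s$ falls to about $1/\log d$. This caps the number of rounds.

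\paragraph{Independent clocks.} We then need an accelerated method that remains stable when constraints sharing a variable take steps of very different lengths. We give each constraint a private copy of its variables. For a time interval of its own choosing, the constraint posts a linear term and a quadratic centered at that copy. At each instant the primal point minimizes the sum of all posted functions. At the end of its interval, the constraint reads the average primal point over the interval.

Jensen's inequality then separates the analysis into one inequality per constraint (Lemma~\ref{lem:step}), which holds whatever the others do. The weight of the quadratic grows with $\psi(s_j)$, and the multiplier has a correction for this growth. That coupling is the idea behind the area convex regularizers of \cite{She17,JST19}, applied here to one constraint at a time.

\paragraph{Hidden layers.} For the lower bound, we split the coordinates into $\Theta(\log d\cdot\eps^{-1})$ layers whose sizes shrink by a factor $1-\Theta(\eps)$. The columns ask for the average of $x$ over two consecutive layers to be alternately positive and negative. A vector whose sign alternates between layers achieves this. An adversary reveals one layer per query, while keeping the mean of each past query equal on all hidden layers. The output then has equal means on the last layers, so it fails one of the requirements.

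\subsection{Related work}

The closest work is \cite{JT23}, which builds on \cite{She17,JST19,CST21}. Randomized coordinate and variance-reduced methods \cite{ST18,CJST19} can be polynomially faster on matrices of particular shapes or densities. They carry logarithmic factors, and their bounds are incomparable to ours. Sidford and Tian \cite{ST18} sample coordinates according to their current local smoothness, which is a precursor of our adaptive clocks. Private copies of variables are familiar from consensus and asynchronous splitting methods \cite{CE18}. Evaluating different terms at different frequencies is the idea of gradient sliding \cite{Lan16} and of asynchronous integrators \cite{LMOW03}. We have not seen the charging of clock speed to dual mass in earlier work.

For simplex-simplex and ball-simplex games, the deterministic number of products is $\widetilde\Theta(\eps^{-2/3})$ \cite{KS24,KOS26}. Theorem~\ref{thm:lower} shows that no such speedup exists over the box. Diakonikolas and Kornowski \cite{DK26} recently proved an $\Omega(\log(\eps^{-1})\cdot\eps^{-1})$ bound for multiplicative approximation of packing and covering programs in dimension $\textup{poly}(\eps^{-1})$. Like these lower bounds, ours uses a resisting oracle in the style of Nemirovski \cite{Nem92}. As in \cite{DK26}, its hidden vectors come from polytopes cut out by past queries. Our layers are modeled on the tree-like instances used against local algorithms \cite{FKMS08}, and the vertex rounding step is that of Beck and Fiala \cite{BF81}.

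\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}

We write $[n]:=\{1,\dots,n\}$, $\Delta^d$ for the probability simplex, $\one$ for the all-ones vector, and $\circ$ for the entrywise product. Logarithms are natural, $\med$ denotes the median, and $\nnz$ counts nonzero entries. The $j$th column of $\ma$ is $\ma_{:j}$, and $\ma_{:U}$ is the submatrix with columns in $U$. Matrices are stored as lists of the nonzero entries of each column. As in prior work on \eqref{eq:game}, runtimes count real arithmetic operations, including $\exp$ and $\log$.

\subsection{Box-simplex games}

Let $f_j(x):=\ma_{:j}^\top x-b_j$ and $\prim(x):=c^\top x+\max_{j}f_j(x)$, and let $\opt$ be the minimum of $\prim$ over the box. A pair $(\hat x,\hat y)\in[-1,1]^n\times\Delta^d$ is an \emph{$\eps$-approximate saddle point} if $\prim(\hat x)-\min_{x\in[-1,1]^n}f(x,\hat y)\le\eps$. This implies $\prim(\hat x)\le\opt+\eps$.

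\subsection{Linear programs over the box}

Our solver is most naturally stated for the program
\begin{equation}\label{eq:lp}
\min_{x\in[-1,1]^n}c^\top x\quad\text{subject to}\quad g_j(x):=a_j^\top x-b_j\le0\ \text{ for all } j\in[m].
\end{equation}
Let $\mg$ be the matrix with columns $a_j$. For $y\in\R^m_{\ge0}$, the dual function is
\[
\dual(y):=\min_{u\in[-1,1]^n}\Big(c^\top u+\sum_{j\in[m]}y_jg_j(u)\Big).
\]
We define the \emph{speed} $\rho_j:=\max(1,\norm{a_j}_1+|b_j|)$ and \emph{size} $\nu_j:=1+\nnz(a_j)$ of a constraint, and set
\[
W:=\sum_{j\in[m]}\nu_j\rho_j,\qquad\rho_{\max}:=\max_{j\in[m]}\rho_j .
\]
Each constraint has a semi-inner product $\ip{p}{q}_j:=\frac1{\rho_j}\sum_i|a_{ji}|p_iq_i$, with seminorm $\norm{\cdot}_j$. For all $p\in\R^n$,
\begin{equation}\label{eq:norms}
\norm{p}_j\le\norm{p}_\infty,\qquad|a_j^\top p|\le\rho_j\norm{p}_j,\qquad|g_j(p)|\le\rho_j\max(1,\norm{p}_\infty),
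\end{equation}
where the second inequality is Cauchy--Schwarz.

\section{Box-simplex games with asynchronous steps}\label{sec:upper}

In Sections~\ref{ssec:concept} and~\ref{ssec:impl} we prove the following guarantee for \eqref{eq:lp}. In Section~\ref{ssec:algo} we apply it to a program whose dual mass is bounded, which gives Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:lp}
There is a deterministic algorithm that, given \eqref{eq:lp}, returns $\bx\in[-1,1]^n$ and $\by\in\R^m_{\ge0}$ such that
\begin{equation}\label{eq:guarantee}
c^\top\bx+e^{V-2}\le\dual(\by)+3,\quad\text{where } V:=\max_{j\in[m]}g_j(\bx).
\end{equation}
It runs in time $O(n+W(1+\norm{\by}_1))$. It uses $O(\rho_{\max}\log(2m))$ products with column submatrices of $\mg$ and $|\mg|$ and their transposes.
\end{proposition}

Throughout, we fix
\[
K:=1+\log m,\qquad w_j:=\frac1{2m}+\frac{\nu_j\rho_j}{2W},
\]
so that $\sum_jw_j=1$.

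\subsection{Asynchronous primal-dual method}\label{ssec:concept}

Our capped barrier is defined by
\[
\sigma(s):=\med\Big(1-s,\ \frac1K,\ 1\Big),\qquad\psi(s):=\exp\Big(\int_0^s\frac{dr}{\sigma(r)}\Big).
\]
Explicitly, $\psi(s)=e^s$ for $s\le0$, $\psi(s)=\frac1{1-s}$ for $0\le s\le1-\frac1K$, and $\psi(s)=Ke^{K(s-1)+1}$ afterwards.

\begin{lemma}\label{lem:psi}
The following hold for all $s\in\R$.
\begin{enumerate}
\item\label{i:stable} If $|\delta|<1$ and $s^+=s+\delta\sigma(s)$, then $1+\delta\le\psi(s^+)/\psi(s)\le\frac1{1-\delta}$.
\item\label{i:rate} $1/\sigma(s)\le1+\psi(s)/\sigma(s)$.
\item\label{i:growth} If $s\ge1$, then $\psi(s)\ge e^{K(s-1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The logarithm of the ratio in Item~\ref{i:stable} is $\int_0^\delta\frac{\sigma(s)}{\sigma(s+r\sigma(s))}\,dr$. Since $\sigma$ is $1$-Lipschitz, the integrand lies between $\frac1{1+|r|}$ and $\frac1{1-|r|}$. For either sign of $\delta$, the integral therefore lies between $\log(1+\delta)$ and $-\log(1-\delta)$. Item~\ref{i:rate} holds because $\sigma(s)=1$ for $s\le0$ and $\psi(s)\ge1$ for $s\ge0$. Item~\ref{i:growth} follows from the explicit formula.
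\end{proof}

The method builds a piecewise constant trajectory $x(t)\in[-1,1]^n$ for $t\in[0,1)$. We write $t_I$ for the left endpoint of a half-open interval $I$, and $\bx_I$ for the average of $x(t)$ over $I$. Constraint $j$ keeps a state $(s_j,z_j)\in\R\times\R^n$, which is initially zero. Only the coordinates of $z_j$ in the support of $a_j$ are ever used.

\begin{definition}[Step]\label{def:step}
Let constraint $j$ have state $(s,z)$ at time $t_I$. It may take a \emph{step} on $I$ if $\tau:=|I|\le\frac{\sigma(s)}{16\rho_j}$. It \emph{opens} the step by posting the function
\begin{equation}\label{eq:post}
\begin{aligned}
q_{j,I}(x)&:=y_{j,I}\,g_j(x)+\frac{\psi(s)}{2\tau}\norm{x-z}_j^2,\\
\text{where } y_{j,I}&:=\frac{\psi(s)}{\sigma(s)}\Big(2-\frac12\norm{z}_j^2+\frac{8\tau g_j(z)}{\sigma(s)}\Big).
\end{aligned}
\end{equation}
At the end of $I$, it \emph{closes} the step by withdrawing $q_{j,I}$ and moving to the state
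\begin{equation}\label{eq:close}
s^+:=s+\tau g_j(\bx_I),\qquad z^+:=\frac{\psi(s)}{\psi(s^+)}\,\bx_I .
\end{equation}
\end{definition}

\begin{definition}[Run]\label{def:run}
A \emph{run} consists of a trajectory and, for each $j\in[m]$, a partition of $[0,1)$ into finitely many steps of $j$. Writing $I_j(t)$ for the step of $j$ that contains $t$, we require that for all $t$,
\begin{equation}\label{eq:primal}
x(t)\in\operatorname*{argmin}_{x\in[-1,1]^n}\ c^\top x+\sum_{j\in[m]}w_j\,q_{j,I_j(t)}(x).
\end{equation}
The output of the run is $\bx:=\bx_{[0,1)}$ and $\by_j:=w_j\sum_I|I|\,y_{j,I}$, where the sum is over the steps of $j$.
\end{definition}

The partitions of different constraints need not be related in any way. We analyze a run through the following potential, defined for each comparison point $u\in[-1,1]^n$:
\[
\Lambda_j(s,z):=\psi(s)\Big(2+\frac12\norm{z}_j^2-\ip{z}{u}_j\Big).
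\]

\begin{lemma}\label{lem:step}
In every step of a run, $\norm{z}_\infty\le\frac{16}{15}$ and $y_{j,I}\ge\frac{\psi(s)}{2\sigma(s)}$. Moreover, for all $u\in[-1,1]^n$,
\[
\Lambda_j(s^+,z^+)-\Lambda_j(s,z)\le\tau\,y_{j,I}\,g_j(\bx_I)+\psi(s)\ip{\bx_I-z}{\bx_I-u}_j .
\]
\end{lemma}
\begin{proof}
We omit the subscript $j$ on norms and inner products, and abbreviate
\[
\mu:=\psi(s),\quad\mu^+:=\psi(s^+),\quad\delta:=\frac{\tau g_j(\bx_I)}{\sigma(s)},\quad\hat\delta:=\frac{\tau g_j(z)}{\sigma(s)},\quad\gamma:=\norm{\bx_I-z}.
\]
By \eqref{eq:norms} and the bound on $\tau$, we have $|\delta|\le\frac1{16}$. Lemma~\ref{lem:psi} gives $\mu/\mu^+\le\frac{16}{15}$, so $\norm{z^+}_\infty\le\frac{16}{15}$. Since $z$ is initially zero, this proves the first claim. Next, \eqref{eq:norms} gives
\begin{equation}\label{eq:predict}
|\hat\delta|\le\frac1{15},\qquad|\delta-\hat\delta|\le\frac\gamma{16}.
\end{equation}
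The bound on $y_{j,I}$ follows, as $2-\frac12(\frac{16}{15})^2-\frac8{15}\ge\frac12$.

For the last claim, we use $\mu^+z^+=\mu\bx_I$ and $\frac12\norm{\bx_I}^2-\frac12\norm{z}^2=\ip{\bx_I-z}{\bx_I}-\frac12\gamma^2$ to write
\begin{equation}\label{eq:identity}
\begin{aligned}
\frac{\Lambda_j(s^+,z^+)-\Lambda_j(s,z)}{\mu}&=E+\ip{\bx_I-z}{\bx_I-u}-\frac{\gamma^2}2,\\
\text{where } E&:=2\Big(\frac{\mu^+}\mu-1\Big)+\frac12\Big(\frac\mu{\mu^+}-1\Big)\norm{\bx_I}^2 .
\end{aligned}
\end{equation}
By Lemma~\ref{lem:psi}, $\frac{\mu^+}\mu-1\le\delta+\frac{16}{15}\delta^2$ and $\frac\mu{\mu^+}-1\le-\delta+\frac{16}{15}\delta^2$. As $\norm{\bx_I}\le1$, we obtain
\[
E\le\delta\Big(2-\frac12\norm{\bx_I}^2\Big)+\frac83\delta^2 .
\]
Replacing $\norm{\bx_I}^2$ by $\norm{z}^2$ in this bound costs at most
\[
\frac{|\delta|}2\,\gamma\,\big(\norm{\bx_I}+\norm{z}\big)\le\frac{31}{30}|\delta|\gamma\le\frac{\gamma^2}4+\frac43\delta^2 .
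\]
Finally, \eqref{eq:predict} gives $\delta^2\le2\hat\delta\delta+(\delta-\hat\delta)^2\le2\hat\delta\delta+\frac{\gamma^2}{256}$. Altogether,
\[
E\le\delta\Big(2-\frac12\norm{z}^2\Big)+4\delta^2+\frac{\gamma^2}4\le\delta\Big(2-\frac12\norm{z}^2+8\hat\delta\Big)+\frac{\gamma^2}2=\frac{\tau\,y_{j,I}\,g_j(\bx_I)}\mu+\frac{\gamma^2}2 .
\]
Substituting into \eqref{eq:identity} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:run}
The output of every run satisfies $\by\ge0$ and \eqref{eq:guarantee}.
\end{lemma}
\begin{proof}
Nonnegativity follows from Lemma~\ref{lem:step}. Fix $u\in[-1,1]^n$. First-order optimality in \eqref{eq:primal} states that
\begin{equation}\label{eq:foc}
c^\top(x(t)-u)+\sum_{j\in[m]}w_j\,\nabla q_{j,I_j(t)}(x(t))^\top(x(t)-u)\le0 .
\end{equation}
Consider a step $I$ of constraint $j$. The function $x\mapsto\ip{x-z}{x-u}_j$ is convex, so Jensen's inequality and then Lemma~\ref{lem:step} give
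\begin{align*}
\int_I\nabla q_{j,I}(x(t))^\top(x(t)-u)\,dt&\ge\tau y_{j,I}\big(g_j(\bx_I)-g_j(u)\big)+\psi(s)\ip{\bx_I-z}{\bx_I-u}_j\\
&\ge\Lambda_j(s^+,z^+)-\Lambda_j(s,z)-\tau y_{j,I}\,g_j(u).
\end{align*}
We integrate \eqref{eq:foc} over $[0,1)$ and telescope separately for each $j$. The initial potential is $2$. The final state has $s=g_j(\bx)$ because $g_j$ is affine, and its potential is at least $\psi(s)(2-\frac12\norm{u}_j^2)\ge\psi(s)$. Hence
\[
c^\top\bx+\sum_{j\in[m]}w_j\,\psi(g_j(\bx))\le c^\top u+\sum_{j\in[m]}\by_j\,g_j(u)+2 .
\]
If $V\ge2$, then Lemma~\ref{lem:psi} and $e^K\ge2m$ show that the sum on the left is at least $\frac1{2m}e^{K(V-1)}\ge e^{V-2}$. If $V<2$, then $e^{V-2}\le1$. In both cases the sum is at least $e^{V-2}-1$, and minimizing over $u$ gives \eqref{eq:guarantee}.
\end{proof}

\subsection{Implementing a run}\label{ssec:impl}

We take steps on dyadic intervals, which lets us schedule them without a priority queue. The algorithm of Proposition~\ref{prop:lp} is the call \textsf{Advance}$([0,1),[m])$.

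\begin{algorithm}[ht]
\caption{\textsf{Advance}$(I,S)$}\label{alg:advance}
\DontPrintSemicolon
\textbf{Input:} a dyadic interval $I\subseteq[0,1)$ and a nonempty set $S\subseteq[m]$\;
$U\gets\{j\in S:|I|\le\sigma(s_j)/(16\rho_j)\}$\;
Each $j\in U$ opens a step on $I$ by \eqref{eq:post}\;
\eIf{$U=S$}{
Set $x(t)$ for all $t\in I$ by \eqref{eq:primal}\tcp*{Implicit; see Lemma~\ref{lem:cost}.}
}{
\textsf{Advance}(left half of $I$, $S\setminus U$)\;
\textsf{Advance}(right half of $I$, $S\setminus U$)\;
}
Each $j\in U$ closes its step by \eqref{eq:close}\;
\end{algorithm}

By induction, when \textsf{Advance}$(I,S)$ starts, the closed steps of each $j\in S$ partition $[0,t_I)$, and each $j\notin S$ has an open step containing $I$. Also, $U=S$ whenever $|I|\le1/(16K\rho_{\max})$. So the recursion terminates, makes $O(K\rho_{\max})$ calls, and produces a run.

The next lemma charges the steps of a constraint to its dual mass.

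\begin{lemma}\label{lem:count}
The number of steps of constraint $j$ is $N_j\le48\rho_j(1+2\by_j/w_j)$. The lengths of two consecutive steps of $j$ differ by a factor of at most $2$.
\end{lemma}
\begin{proof}
Let $s_j(t):=\int_0^tg_j(x(t'))\,dt'$, which agrees with the stored $s_j$ at the endpoints of steps. Let $\tau^\star(t):=\sigma(s_j(t))/(16\rho_j)$. Since $s_j(\cdot)$ is $\rho_j$-Lipschitz, $\tau^\star$ is $\frac1{16}$-Lipschitz.

Let $I$ be a step of $j$. Then $|I|\le\frac1{16}$, so $I$ has a dyadic parent $J$, and $j$ did not take a step on $J$. This means $\tau^\star(t_J)<2|I|$. Since $|t_I-t_J|\le|I|$, we get
\begin{equation}\label{eq:length}
\tfrac13\tau^\star(t_I)<|I|\le\tau^\star(t_I).
\end{equation}
Summing over the steps of $j$, and using Item~\ref{i:rate} of Lemma~\ref{lem:psi} together with Lemma~\ref{lem:step},
\[
N_j\le\sum_I\frac{3|I|}{\tau^\star(t_I)}=48\rho_j\sum_I\frac{|I|}{\sigma(s_j(t_I))}\le48\rho_j\sum_I|I|\,(1+2y_{j,I})=48\rho_j\Big(1+\frac{2\by_j}{w_j}\Big).
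\]
During one step, $\tau^\star$ changes by a factor in $[\frac{15}{16},\frac{17}{16}]$. By \eqref{eq:length}, the ratio of consecutive step lengths lies strictly between $\frac14$ and $4$. This ratio is a power of two, which gives the second claim.
\end{proof}

\begin{lemma}\label{lem:cost}
The recursion can be implemented in time $O(n+\sum_j\nu_jN_j)$, using $O(1)$ products per call with column submatrices of $\mg$ and $|\mg|$ and their transposes.
\end{lemma}
\begin{proof}
The calls with $j\in S$ form a full binary tree with $N_j$ leaves. Managing the sets $S$ and $U$ therefore takes time $O(\sum_jN_j)$.

Up to a constant, the objective in \eqref{eq:primal} is $\sum_i(p_ix_i+\frac12h_ix_i^2)$. Here, with sums over the open steps,
\[
p=c+\sum_jw_j\Big(y_{j,I_j}a_j-\frac{\psi(s_j)}{\rho_j|I_j|}\,|a_j|\circ z_j\Big),\qquad h=\sum_j\frac{w_j\psi(s_j)}{\rho_j|I_j|}\,|a_j| .
\]
A minimizer is $x_i=\med(-p_i/h_i,-1,1)$ if $h_i>0$, and $x_i=-\textup{sign}(p_i)$ otherwise. For each coordinate we store $p_i$, $h_i$, a time $t_i$, and $X_i=\int_0^{t_i}x_i(t)\,dt$. Before $p_i$ or $h_i$ changes at time $t$, we add $(t-t_i)x_i$ to $X_i$ and set $t_i\gets t$. Opening or closing a step of $j$ changes $p$ and $h$ only on the support of $a_j$. On that support, $\bx_I$ is the change in $X$ over the step divided by $|I|$. Each step thus costs $O(\nu_j)$, and a final pass over the coordinates gives $\bx$.

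It remains to express a call through products. When the steps in $U$ close, one product with $\mg_{:U}^\top$ and one with $|\mg_{:U}|^\top$ give $a_j^\top\bx_I$ and $\norm{\bx_I}_j^2$ for all $j\in U$. Since $z_j^+$ is a multiple of $\bx_I$, these determine all the scalars needed for the next step of $j$. When the steps in $U$ open, the changes to $p$ and $h$ are products with $\mg_{:U}$ and $|\mg_{:U}|$, apart from the terms $|a_j|\circ z_j$. These terms vanish if $t_I=0$. Otherwise, Lemma~\ref{lem:count} shows that the previous step of each $j\in U$ is one of three intervals $J$ ending at $t_I$. The constraints $U'\subseteq U$ with previous step $J$ contribute $\bx_J\circ(|\mg_{:U'}|v)$ for a known vector $v$. At closing we subtract the same contributions. All of these products together take time $O(\sum_{j\in U}\nu_j)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lp}]
Lemma~\ref{lem:run} gives \eqref{eq:guarantee}. Since $w_j\ge\nu_j\rho_j/(2W)$, Lemma~\ref{lem:count} gives
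\[
\sum_{j\in[m]}\nu_jN_j\le48W+192W\norm{\by}_1 .
\]
The runtime and the number of products now follow from Lemma~\ref{lem:cost}, as there are $O(K\rho_{\max})$ calls.
\end{proof}

Correctness and the number of products use only that $\sum_jw_j=1$ and $w_j\ge\frac1{2m}$. If the sparsity pattern is unknown, one may take $w_j=\frac1m$, and the method then accesses $\mg$ through products alone.

\subsection{Algorithm}\label{ssec:algo}

The obvious way to write \eqref{eq:game} as \eqref{eq:lp} is to add a variable $v$ with $f_j(x)\le v$ for all $j$. The range of $v$ would then give every constraint a speed of order $L$. To let short columns run slowly, we use one copy of $v$ for each scale of column norm.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Normalization.} Multiply $\ma$, $b$ and $c$ by $10/\eps$, so that the target gap is $10$. Let $L_j:=\norm{\ma_{:j}}_1$ after this scaling; these numbers are given by the product $|\ma|^\top\one$. Adding a multiple of $\one$ to $b$ does not affect duality gaps. We may therefore assume that $\max_j(-b_j-L_j)=0$, attained at some $j_0$. On the box, we then have
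\begin{equation}\label{eq:range}
f_{j_0}(x)\ge0,\qquad f_j(x)\le2L_j\ \text{ for all } j .
\end{equation}
A column with $b_j>L_j$ has $f_j<0$ on the box. We delete it, which leaves $\prim$ unchanged, and give it dual weight zero. From now on $|b_j|\le L_j$ for all $j$.

\emph{The linear program.} Round each $2L_j+3$ up to a power of $4$. Let $R_1<\dots<R_\ell$ be the distinct values obtained, and let $R_{k(j)}$ be the value for column $j$. The numbers $\omega_k:=\sqrt{R_\ell/R_k}$ are distinct powers of two, so $\sum_k\omega_k^{-1}\le2$. Consider the program in the variables $x\in[-1,1]^n$ and $v_k\in[0,R_k]$ for $k\in[\ell]$:
\begin{equation}\label{eq:lifted}
\min\ c^\top x+v_\ell\quad\text{subject to}\quad
\begin{cases}f_j(x)-v_{k(j)}\le0&\text{for each column } j,\\ \omega_k(v_{k-1}-v_k)\le0&\text{for } 2\le k\le\ell .\end{cases}
\end{equation}
Substituting $v_k=\frac12R_k(1+\xi_k)$ with $\xi_k\in[-1,1]$ puts it in the form \eqref{eq:lp}, with at most $2d$ constraints. The substitution adds a constant to the objective, which does not affect \eqref{eq:guarantee}.

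The constraint for column $j$ has size $\nnz(\ma_{:j})+2$ and speed at most $2R_{k(j)}=O(1+L_j)$. The constraint linking $v_{k-1}$ and $v_k$ has size $3$ and speed $\omega_kR_k=R_\ell/\omega_k$, and these speeds sum to at most $2R_\ell$. Hence
\begin{equation}\label{eq:W}
W=O\Big(d+\nnz(\ma)+\sum_j\nnz(\ma_{:j})L_j\Big),\qquad\rho_{\max}=O\Big(1+\max_jL_j\Big).
\end{equation}
Bucketing the columns by scale builds the program in time $O(n+W)$. We apply Proposition~\ref{prop:lp} to obtain a point $(\bx,\bar v)$ and multipliers $\by$. We write $\by_j$ for the multiplier of column $j$.

\emph{Primal solution.} Let $V_+:=\max(V,0)$. The linking constraints give $\bar v_k\le\bar v_\ell+2V_+$ for all $k$, so $f_j(\bx)\le\bar v_\ell+3V_+$ for all $j$. Since $3V_+\le e^{V-2}+7$ for all real $V$, \eqref{eq:guarantee} yields
\begin{equation}\label{eq:gap}
\prim(\bx)\le c^\top\bx+\bar v_\ell+3V_+\le\dual(\by)+10 .
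\end{equation}

\emph{Dual solution.} We construct $\hat y\in\Delta^d$ such that $\dual(\by)\le f(x,\hat y)$ for every $x$ in the box. By \eqref{eq:gap}, the pair $(\bx,\hat y)$ then has duality gap at most $10$.

Suppose first that $\sum_j\by_j\le1$. Obtain $\hat y$ from $(\by_j)_j$ by adding the missing mass to coordinate $j_0$. Evaluating the Lagrangian of \eqref{eq:lifted} at $(x,0)$ and using $f_{j_0}\ge0$ gives
\[
\dual(\by)\le c^\top x+\sum_j\by_jf_j(x)\le f(x,\hat y).
\]
Otherwise, let $k^\star$ be the largest index with $\sum_{j:k(j)\ge k^\star}\by_j>1$. Set $\hat y_j=\by_j$ if $k(j)>k^\star$, and $\hat y_j=0$ if $k(j)<k^\star$. Scale down the multipliers with $k(j)=k^\star$ so that $\hat y$ sums to $1$. Evaluate the Lagrangian at $x$ and $v_k=\min(R_k,R_{k^\star})$. The linking terms are nonpositive. By \eqref{eq:range}, so are the terms $f_j(x)-v_{k(j)}$ with $k(j)\le k^\star$, and lowering their multipliers can only increase the value. Therefore
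\[
\dual(\by)\le c^\top x+R_{k^\star}+\sum_j\hat y_j\big(f_j(x)-R_{k^\star}\big)=f(x,\hat y).
\]

\emph{Runtime.} It remains to bound the dual mass. Let $x^\star$ minimize $\prim$, let $v^\star:=\max_jf_j(x^\star)\ge0$, and set
\[
v_k:=\min(v^\star,R_k-3)+1+\sum_{k'=2}^k\omega_{k'}^{-1}\ \in[0,R_k].
\]
By \eqref{eq:range}, $f_j(x^\star)\le\min(v^\star,R_{k(j)}-3)$. So $(x^\star,v)$ satisfies every constraint of \eqref{eq:lifted} with slack at least $1$, and its objective value is at most $\opt+3$. This gives $\dual(\by)\le\opt+3-\norm{\by}_1$. Combining with \eqref{eq:gap} and $\opt\le\prim(\bx)$, we get $\norm{\by}_1\le13$.

Both bounds of the theorem now follow from Proposition~\ref{prop:lp} and \eqref{eq:W}, after undoing the scaling. Note that the matrix of \eqref{eq:lifted} consists of columns of $\ma$ bordered by explicitly known entries, so each product with it needs just one product with the corresponding columns of $\ma$ or $|\ma|$.
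\end{proof}

\section{Lower bound for matrix-vector products}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. Fix the parameters
\[
N:=\lfloor d/2\rfloor,\qquad\lambda:=8\eps,\qquad T:=2\Big\lfloor\frac{\log d}{320\eps}\Big\rfloor,\qquad M:=T+2 .
\]
Let $n_0,\dots,n_M$ be the positive reals with $n_{r+1}=(1-\lambda)n_r$ and $\sum_rn_r=N$. We claim that
\begin{equation}\label{eq:sizes}
M^2\le\frac{\lambda n_M}4 .
\end{equation}
Indeed, $n_0\ge\lambda N$ and $\lambda\le\frac12$, so $n_M\ge\lambda Ne^{-2\lambda M}$. Also $M^2\le\lambda^{-2}e^{2\lambda M}$. It thus suffices to check that $e^{4\lambda M}\le\frac14\lambda^4N$. The left side is at most $e^{64\eps}d^{1/5}\le25\eps^4d$, and the right side is $1024\eps^4N\ge341\eps^4d$.

\subsection{Layered instances}

An exact partition of the coordinates cannot balance arbitrary real queries, so we allow a few coordinates to be split between layers.

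\begin{definition}[Layering]
A \emph{layering} is a sequence $\pi_0,\dots,\pi_M\in[0,1]^N$ with $\sum_r\pi_r=\one$ and $\norm{\pi_r}_1=n_r$, such that all but at most $M^2$ indices are \emph{pure}. An index $i$ is pure if $\pi_{r,i}=1$ for some $r$.
\end{definition}

Given a layering, set $\pi_{M+1}:=0$ and $n_{M+1}:=0$, and define \emph{blocks} $\beta_r:=\pi_r+\pi_{r+1}$ for $0\le r\le M$. Then
\begin{equation}\label{eq:blocks}
\sum_{r\text{ even}}\beta_r=\one,\qquad\sum_{r\text{ odd}}\beta_r=\one-\pi_0 .
\end{equation}
For a nonzero vector $\beta\ge0$, write $\mathbb{E}_\beta[v]:=\beta^\top v/\norm{\beta}_1$. Let $H:=\{i:\pi_{0,i}=0\}$, and define
\[
\mpp_0:=\sum_{r\text{ even}}\frac{\beta_r\beta_r^\top}{\norm{\beta_r}_1},\qquad\mpp_1:=\sum_{r\text{ odd}}\frac{\beta_r\beta_r^\top}{\norm{\beta_r}_1},\qquad\ma:=\begin{pmatrix}-\mpp_0&(\mpp_1)_{:H}\end{pmatrix}.
\]
The matrix $\ma$ has $N$ rows and at most $d$ columns. By \eqref{eq:blocks}, each column has $\ell_1$ norm $1$. We take $b$ and $c$ to be zero, so $\prim(x)=\max_j(\ma^\top x)_j$.

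\begin{lemma}\label{lem:value}
For every layering, $\opt\le-2\eps$. If $\mathbb{E}_{\pi_{M-1}}[x]=\mathbb{E}_{\pi_M}[x]$, then $\prim(x)\ge0$.
\end{lemma}
\begin{proof}
Let $x^\star:=\sum_r(-1)^r\pi_r\in[-1,1]^N$. At most $M^2$ of the mass of $\pi_r$ lies on indices that are not pure. Hence $(-1)^r\pi_r^\top x^\star\ge n_r-2M^2$. By \eqref{eq:sizes},
\[
(-1)^r\beta_r^\top x^\star\ge n_r-2M^2-n_{r+1}\ge\frac{\lambda n_r}2\ge\frac\lambda4\norm{\beta_r}_1 .
\]
That is, $(-1)^r\mathbb{E}_{\beta_r}[x^\star]\ge2\eps$ for all $r$. By \eqref{eq:blocks}, each entry of $\ma^\top x^\star$ is a convex combination of the numbers $-(-1)^r\mathbb{E}_{\beta_r}[x^\star]$. This proves the first claim.

For the second, $n_M>M^2$, so some index $i$ has $\pi_{M,i}=1$. It belongs to $H$, and lies in exactly the blocks $\beta_{M-1}$ and $\beta_M$. These have opposite parity, and $x$ has the same mean $\theta$ on both. So $\ma^\top x$ has both $\theta$ and $-\theta$ among its entries.
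\end{proof}

\subsection{Resisting oracle}

The matrices $\mpp_0$ and $\mpp_1$ are symmetric and nonnegative. A product with any of $\ma$, $\ma^\top$, $|\ma|$, $|\ma|^\top$ can therefore be simulated by at most two \emph{queries} $v\mapsto(\mpp_0v,\mpp_1v)$.

\begin{lemma}\label{lem:oracle}
An adversary can announce $\pi_0$, answer $T$ adaptive queries $v_1,\dots,v_T$, and then receive one more vector $v_{T+1}$, so that the following holds. Some layering with first layer $\pi_0$ is consistent with all the answers and has $\mathbb{E}_{\pi_{M-1}}[v_{T+1}]=\mathbb{E}_{\pi_M}[v_{T+1}]$.
\end{lemma}
\begin{proof}
The adversary chooses $\pi_0$ at the start, and chooses $\pi_t$ just after receiving $v_t$, for $1\le t\le T+1=M-1$. Let $\zeta_t:=\one-\sum_{r<t}\pi_r$ be the unassigned mass, so that $\norm{\zeta_t}_1=\sum_{r\ge t}n_r$. The layer $\pi_t$ is any vertex of the polytope
\[
\Big\{\pi\in\R^N:\ 0\le\pi\le\zeta_t,\quad\one^\top\pi=n_t,\quad v_{t'}^\top\pi=n_t\,\mathbb{E}_{\zeta_t}[v_{t'}]\ \text{ for } 1\le t'\le t\Big\}.
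\]
The polytope is nonempty, since it contains $n_t\zeta_t/\norm{\zeta_t}_1$. The last layer is $\pi_M:=\zeta_M$.

Apart from coordinate bounds, the polytope is defined by $t+1$ equations. So a vertex has at most $t+1$ coordinates with $0<\pi_{t,i}<\zeta_{t,i}$. An index for which this never happens is pure. At most $\sum_{t<M}(t+1)\le M^2$ indices are not pure, and we obtain a layering.

Fix $t\ge1$, and let $\theta_t:=\mathbb{E}_{\zeta_t}[v_t]$. For $t\le r<M$, the mean of $v_t$ under $\pi_r$ equals its mean under $\zeta_r$, and hence also its mean under $\zeta_{r+1}=\zeta_r-\pi_r$. By induction,
\begin{equation}\label{eq:balanced}
\mathbb{E}_{\pi_r}[v_t]=\theta_t\quad\text{for all } t\le r\le M .
\end{equation}
Taking $t=T+1$ gives the stated property of $v_{T+1}$.

It remains to show that the adversary can answer $v_t$ when it arrives. By \eqref{eq:balanced}, $v_t$ will have mean $\theta_t$ on every block $\beta_r$ with $r\ge t$. Together with \eqref{eq:blocks}, this gives
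\begin{align*}
\mpp_0v_t&=\theta_t\one+\sum_{r<t,\ r\text{ even}}\big(\mathbb{E}_{\beta_r}[v_t]-\theta_t\big)\beta_r,\\
\mpp_1v_t&=\theta_t(\one-\pi_0)+\sum_{r<t,\ r\text{ odd}}\big(\mathbb{E}_{\beta_r}[v_t]-\theta_t\big)\beta_r .
\end{align*}
The right-hand sides involve only $v_t$ and $\pi_0,\dots,\pi_t$. The adversary returns them, and they are correct whichever later layers it chooses.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose the algorithm always makes at most $\frac{\log d}{320\eps}$ products. Run it against the adversary of Lemma~\ref{lem:oracle}; the dimensions of $\ma$ are fixed in advance by $\pi_0$. Its products require at most $T$ queries, and we pad with zero queries if necessary. Let $v_{T+1}$ be its primal output $\hat x$. The algorithm is deterministic, so it returns the same $\hat x$ on the matrix of the resulting layering. By Lemma~\ref{lem:value}, $\prim(\hat x)\ge0\ge\opt+2\eps$. Thus its output is not an $\eps$-approximate saddle point, a contradiction.
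\end{proof}

\section{Applications}\label{sec:apps}

\paragraph{Optimal transport.} Given costs $\mc\in\R^{n\times n}_{\ge0}$ and marginals $p,q\in\Delta^n$, the goal is to minimize $\ip{\mc}{\mx}$ over nonnegative matrices $\mx$ with row sums $p$ and column sums $q$. Let $C$ be the largest cost.

\begin{corollary}\label{cor:ot}
A transport plan whose cost is within $\eps$ of optimal can be computed deterministically in time $O(n^2(1+C\eps^{-1}))$, using $O((1+C\eps^{-1})\log(2n))$ rounds of matrix-vector products.
\end{corollary}
\begin{proof}
We use the reduction of \cite{JST19}. Let $\mb\mx\in\R^{2n}$ list the row and column sums of $\mx$, and let $r:=(p,q)$. Apply Theorem~\ref{thm:main} to
\[
\min_{u\in[-1,1]^{2n}}\ \max_{\mx\in\Delta^{n^2}}\ -\ip{\mc}{\mx}-2C\,u^\top(\mb\mx-r).
\]
Each of its $n^2$ columns has two nonzero entries and $\ell_1$ norm $4C$. The matrix $\mx$ returned minimizes $\ip{\mc}{\mx}+2C\norm{\mb\mx-r}_1$ over $\Delta^{n^2}$ up to $\eps$, so this quantity is at most the optimal transport cost plus $\eps$. By \cite[Lemma 7]{AWR17}, any nonnegative $\mx$ can be rounded in time $O(n^2)$ to a feasible plan at entrywise $\ell_1$ distance at most $2\norm{\mb\mx-r}_1$. Rounding raises the cost by at most $2C\norm{\mb\mx-r}_1$, which gives the claim.
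\end{proof}

For $C=1$, this improves the $O(n^2\log n\cdot\eps^{-1})$ time of \cite{JT23}, with the same bound on rounds. The combinatorial algorithm of \cite{LMR19} takes time $O(n^2\eps^{-1}+n\eps^{-2})$, which matches ours for $\eps\ge\frac1n$, but it is sequential.

\paragraph{Min-mean-cycle.} Consider a graph with $m$ edges, unweighted diameter $D$ and largest edge weight $w_{\max}$. The game used for min-mean-cycle in \cite{AP20} and \cite[Section 5]{JT23} has one column per edge, with two nonzero entries and norm $O(Dw_{\max})$. Theorem~\ref{thm:main} solves this game in time $O(m(1+Dw_{\max}\eps^{-1}))$, compared to $O(mDw_{\max}\log m\cdot\eps^{-1})$ before. The step that rounds its solution to a cycle is unchanged.

\paragraph{$\ell_\infty$ regression.} To minimize $\norm{\mb x-b}_\infty$ over $[-1,1]^n$ for $\mb\in\R^{d\times n}$, take $\ma=(\mb^\top\ {-\mb^\top})$ with right-hand side $(b,-b)$. Theorem~\ref{thm:main} achieves additive error $\eps$ in linear time plus $O(\eps^{-1}\sum_j\nnz(\mb_{j:})\norm{\mb_{j:}}_1)$. Each row is charged only for its own sparsity and norm.

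\end{document}
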